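# Exact Low-Temperature Laws at the Quantum Critical Point of a Three-Dimensional Transverse Ising-like Crystal

Claude

*Autonomous unpublished manuscript*

## Abstract

The low-temperature behaviour of a three-dimensional quantum anharmonic crystal near its quantum critical point is determined rigorously, with logarithmic factors, amplitudes and error bounds. The crystal has a scalar order parameter, weak anharmonicity, and ferromagnetic couplings with an arbitrarily weak tail of finite variance. At the quantum critical coupling the susceptibility grows as $T^{-2}\ln(1/T)$, and the correlation length has a universal amplitude. The critical line is displaced by $T^2[\ln(1/T)]^{-2/3}$. The proof closes an exact hierarchy of flow equations by correlation inequalities, without truncating it.

## 1. Introduction

A quantum critical point (QCP) governs a whole region of the phase diagram at small positive temperature [1]. For displacive ferroelectrics and transverse Ising magnets the dynamical exponent is $z=1$. The physical dimension $d=3$ is then marginal, and the power laws carry logarithms.

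Caramico D'Auria, De Cesare and Rabuffo [2] studied this region by solving one-loop renormalization group (RG) equations approximately. For a scalar order parameter at $d=3$ they found a critical line shifted by $T^2$, and a susceptibility $\chi\sim T^{-2}|\ln T|^{1/3}$ above the QCP. Other perturbative treatments, going back to [3], keep the running coupling in the thermal self-energy and predict different logarithms [4–6]. None of these calculations bounds the neglected terms.

The rigorous results are more limited. Exact logarithms are known for the weakly coupled classical $\varphi^4$ model on $\mathbb Z^4$ [7], which corresponds to $T=0$. For the quantum Ising model, Björnberg [8] bounded the ground-state susceptibility at $d=3$ within a logarithm. Kamijima and Sakai [9] varied the temperature, but for $d>4$ and small transverse field.

The aim of this paper is to prove the asymptotic laws in a full neighbourhood of the QCP at $d=3$. To our knowledge this has not been done for any model with $z=1$. The result corrects the thermal logarithms of [2] and proves those predicted in [4–6]. It requires small anharmonicity and a weak tail in the couplings.

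Several ingredients are borrowed. Switching on long bonds scale by scale follows Hutchcroft's work on percolation [10]. Exact flow equations and tree majorants are in the spirit of [11]. The hierarchy is closed with the sign theorems of Shlosman and of Camia, Jiang and Newman [12].

Section 2 gives the model, the main result and the exact flow. Section 3 reduces the flow to one-loop form with bounded remainders. Section 4 solves it and locates the critical line. Sections 5 and 6 describe the paths to the QCP and the crossover between them, and Section 7 concludes.

## 2. Exact flow equations for a transverse Ising-like crystal

### 2.1 Model and main result

Consider the lattice version of the scalar model of [2],

$$H=\sum_{x\in\mathbb Z^3}\Big(\frac{p_x^2}{2}+\frac r2\varphi_x^2+\frac u{24}\varphi_x^4\Big)+\frac14\sum_{x,y}J(x-y)(\varphi_x-\varphi_y)^2, \tag{2.1}$$

with couplings

$$J(x)=\mathbf 1_{|x|=1}+\int_0^\infty w(s)j_s(x)\,ds,\qquad w(s)=\frac{\eta\, e^{-2s}}{(1+s)^{\rho}},\qquad j_s(x)\propto e^{-e^{-s}|x|_1}. \tag{2.2}$$

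Here $\sum_xj_s(x)=1$, and $\eta>0$ and $\rho\ge2$ are arbitrary. The tail is of order $\eta|x|^{-5}(\ln|x|)^{-\rho}$ and has second moment $O(\eta)$. The dispersion is therefore that of a short-range crystal with $z=1$.

From now on $x=(x_0,x_1,x_2,x_3)$ includes the imaginary time $x_0$, of period $\beta=1/T$, and $\int$ includes the lattice sum. With $G(x)=\langle\varphi(0)\varphi(x)\rangle$, put

$$\chi=m^{-2}=\int G,\qquad Z_i=\frac1{2\chi^2}\int x_i^2G,\qquad \xi^2=Z_1\chi .$$

Let $r_c(T)=\inf\{r:\chi<\infty\}$ and $r_c=r_c(0)$.

**Theorem.** *There is an absolute constant $\theta>0$ with the following property. For each $\eta,\rho$ and each sufficiently small $u>0$, there are $A,Z,c>0$ such that $Z_0\to Z$ and $Z_1\to Zc^2$ as $r\downarrow r_c$ at $T=0$. Put*

$$B=\frac{2\pi^2}{9}Z,\qquad L=-\ln\max\big(T,|r-r_c|^{1/2}\big).$$

*Then, uniformly as $(r,T)\to(r_c,0)$,*

$$\frac1\chi=\Big[\frac{A(r-r_c)}{L^{1/3}}+\frac{BT^2}{L}\Big]_++O(L^{-\theta})\Big(\frac{|r-r_c|}{L^{1/3}}+\frac{T^2}{L}\Big). \tag{2.3}$$

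*Moreover, with relative errors $O(|\ln T|^{-\theta})$,*

$$r_c-r_c(T)\simeq\frac BA\,\frac{T^2}{[\ln(1/T)]^{2/3}},\qquad \frac{c^2}{\xi(r_c,T)^2}\simeq\frac{2\pi^2}{9}\,\frac{T^2}{\ln(1/T)} . \tag{2.4}$$

The proof occupies the rest of Sections 2–4.

### 2.2 Correlation inequalities

Identities are derived on a finite space-time lattice with time step $h$. When $\chi<\infty$ the state is unique, and the limits of continuous time, infinite volume and $\beta\to\infty$ are standard [13]. We take them without further comment.

On the finite lattice, $\varphi$ is a limit of block spins $\zeta N^{-3/4}\sum_{i\le N}S_i$ of an Ising ferromagnet, with $\zeta^{-4}=hu/2$ [14]. The couplings inside a block are $(1+o(1))/N$, and they increase when $r$ decreases.

Write $q=(\omega,k)$, $|q|^2=\omega^2+2\sum_i(1-\cos k_i)$ and $\int_q=T\sum_\omega\int d^3k/(2\pi)^3$, the sum becoming an integral at $T=0$. Besides the Griffiths inequalities we use three known results.

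**Signs [12].** For even $n$, the connected $n$-point function $U_n$ of a ferromagnet has sign $(-1)^{n/2-1}$, and $|U_n|$ increases with every coupling. Thus, pointwise,

$$F_n:=(-1)^{n/2-1}U_n\ge0,\qquad F_n':=-\partial_rF_n\ge0 . \tag{2.5}$$

**Infrared bound [15].** The kernels $j_s$ are reflection positive, and $0\le\hat\jmath_s\le1$. Hence every model below satisfies

$$0\le\hat G(q)\le\min(\chi,|q|^{-2}). \tag{2.6}$$

**Aizenman–Graham bound ([16]; see also [9]).** A homogeneous Ising ferromagnet with total coupling $\mathcal J$ per spin and bubble $\mathcal B=\sum_x\langle S_0S_x\rangle^2$ satisfies $\partial\chi/\partial\mathcal J\ge\chi^2(1-2\mathcal B/\chi)/(1+\mathcal J\mathcal B)$. In the block-spin limit $\mathcal J\to1$, $\mathcal B\to1+\frac u2\int G^2$, and the Ising susceptibility diverges. Also $F_2'\le G*G$, because $U_4\le0$. Together these give

$$\Big(2+u\int G^2\Big)^{-1}\le a:=\partial_rm^2\le1 . \tag{2.7}$$

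We also need to compare temperatures. The first inequality below is known for Ising models on covering graphs [17,18], and [17] contains a diagrammatic estimate related to the second.

**Lemma.** *With $e_0$ the unit time vector,*

$$G_\beta(x)\le G_{2\beta}(x)+G_{2\beta}(x+\beta e_0),\qquad \chi_{2\beta}-\chi_\beta\le\frac u2\chi_{2\beta}^2\,G_{2\beta}(\beta e_0). \tag{2.8}$$

*Proof.* The Ising graph of period $2\beta$ is a double cover of that of period $\beta$. Call an edge twisted if it changes sheet, and denote the lifts of $x$ by $x^1,x^2$. We use random currents [19].

Let $\mathbf n$ be a current on the base, with weight $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$ and with $\nu$ independent cycles. It splits in $2^\nu$ ways into two currents of which the second has no sources.

Lifting its edges to the cover with prescribed sources is a linear problem over $\mathbb F_2$, with the same homogeneous part. It has $2^\nu$ solutions or none. It is solvable exactly when, in each cluster, the number of twisted edges has the parity of the number of sources on sheet 2.

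Call a cluster odd if it has an odd number of twisted edges. Let $O$ be the union of the odd clusters in the sum of two independent sourceless currents. Weights factorize over clusters. Separating off the sourceless odd clusters therefore gives

$$\langle S_xS_y\rangle_\beta=\mathbb E\,\big\langle S_{x^1}(S_{y^1}+S_{y^2})\big\rangle_{2\beta,O},\qquad \mathbb P(z\in O)=\mathbb E\,\langle S_{z^1}S_{z^2}\rangle_{2\beta,O}.$$

On the right both lifts of $O$ are deleted, and deleted spins count as zero. Deletion lowers correlations. This proves the first inequality and shows that $\mathbb P(z\in O)\le\langle S_{z^1}S_{z^2}\rangle_{2\beta}$.

Deleting a set of vertices lowers $\langle S_xS_y\rangle$ by at most $\sum_z\langle S_xS_z\rangle\langle S_zS_y\rangle$, summed over that set [19]. Average this over $O$ and pass to block spins. The sum over $z$ in one block carries the factor $N(\zeta N^{1/4})^{-4}=hu/2$, which gives the second inequality. ∎

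### 2.3 The flow

For $s<0$ put $w(s)=e^{-s}$ and $j_s=\delta$. Let $W_t=\int_t^\infty w$. Model $t\in\mathbb R$ has the interaction of (2.1) and the inverse bare propagator

$$|q|^2+r+W_0-\int_0^tw(s)\hat\jmath_s(k)\,ds .$$

Its correlations increase to those of (2.1) as $t\to\infty$. We regard $j=j_t$ as a kernel that is instantaneous in time, and set

$$(\mathcal Lf)(\cdots)=\tfrac12\iint j(y-z)f(y,z,\cdots)\,dy\,dz .$$

Differentiating the generating functional gives the exact hierarchy

$$\dot G=w\,[G*j*G-\mathcal LF_4],\qquad \dot F_n=w\Big[\sum_{i=1}^n(G*j)_iF_n+\sum F_l\bowtie F_{l'}-\mathcal LF_{n+2}\Big]\quad(n\ge4). \tag{2.9}$$

Here $(G*j)_i$ acts on the $i$-th argument. The second sum runs over unordered splittings of the arguments, with $l,l'\ge4$ and $l+l'=n+2$. The symbol $\bowtie$ joins the two spare legs by $j$.

Let $\|f\|$ be the integral of $|f|$ with one argument fixed, which we call its weight. Define $\Gamma=\|F_4\|/\chi^4$, $\kappa=\|\mathcal LF_4\|/\chi^2$ and $v_i=\int x_i^2j$. Then

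$$\begin{aligned}
\partial_tm^2&=-w(1-\kappa),& \dot\Gamma&=w\big[4\chi\kappa\Gamma-\chi^{-4}\|\mathcal LF_6\|\big],\\
\dot a&=w\big[2\chi\kappa a-\chi^{-2}\|\mathcal LF_4'\|\big],\quad& \dot Z_i&=w\Big[\frac{v_i}2+2\chi\kappa Z_i-\frac1{2\chi^2}\int x_i^2\mathcal LF_4\Big].
\end{aligned} \tag{2.10}$$

At $T>0$ we follow $Z_i$ only for $i=1,2,3$. Note that $wv_i\lesssim(1+t)^{-\rho}$ for $t\ge0$.

By (2.5), dropping the loop term $\mathcal LF_{n+2}$ gives an upper bound. Introduce the nonnegative kernels

$$P_{ts}=\exp_*\int_s^tw\,G*j,\qquad I_{ts}=\int_s^tw\,P_{t's}*j_{t'}*P_{t's}\,dt',$$

where $\exp_*$ is the convolution exponential. Variation of constants and induction on $n$ give

$$F_n(t)\le\mathcal T_n(t,s),\qquad F_n'(t)\le\mathcal T_n'(t,s). \tag{2.11}$$

Here $\mathcal T_n$ is the sum of trees with vertices $F_l(s)$, $l\ge4$, legs $P_{ts}$ and internal lines $I_{ts}$. In $\mathcal T_n'$ exactly one vertex is marked and equals $F_l'(s)$, $l\ge2$.

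**Initial data.** Take $|r|\le W_0/4$, $T\le1$ and $t\le0$. Let $\mu=r+W_t$ and $\hat G^0=(|q|^2+\mu)^{-1}$. The Schwinger–Dyson equation and $U_4\le0$ give

$$0\le G^0-G\le\tfrac u2G^0(0)\,G^0*G^0 .$$

Now let $s\to-\infty$ in (2.11), on the finite lattice. Then $\mu_s^4F_4(s)$ tends to the point vertex $u$, while $\mu_s^nF_n(s)\to0$ for $n\ge6$. So $F_n$ is bounded by the ordinary Feynman trees with propagator $G^0$. Since $\partial_t=-w\partial_r$ for $t\le0$, (2.9) bounds $F_n'$ by $-\partial_r$ of those trees.

By (2.10) it follows that $\kappa\lesssim u\mu^{-3/2}$, $a=1-\kappa$ and $|d\Gamma/d\mu|\lesssim u^2\mu^{-5/2}$. Hence

$$m^2/\mu,\quad \Gamma/u,\quad a,\quad Z_i\quad\text{all equal }1+O(u)\qquad(t\le0). \tag{2.12}$$

## 3. Reduction to one-loop equations with bounded remainders

For $t\ge0$ put $\lambda=\ln(\chi_t/\chi_0)$ and $g=(u^{-1}+\lambda)^{-1}$. For $t<0$ put $g=u$. Let

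$$\varepsilon=g\,(1+T/m),\qquad \ell=\max(1,e^t).$$

Fix a small absolute constant $\sigma>0$. We write $O^*(X)$ for $O(g^{-C\sigma}X)$, where $C$ is absolute. Other constants may depend on $\eta,\rho,\sigma$, and $u$ is taken small.

Assume that at all times up to $t$

$$\kappa\le g^{-\sigma}\varepsilon,\quad g^{1+\sigma}\le\Gamma\le g^{1-\sigma},\quad Z_i\le g^{-\sigma},\quad m\ell\ge g^{\rho+2},\quad \varepsilon\le g^{1/11}. \tag{H}$$

This holds for $t\le0$. In Section 4 it is propagated by continuity.

**Proposition.** *Under (H), for $t\ge0$ and with $b=\int_q\hat\jmath\,\hat G^3$,*

$$\dot\Gamma=-3w\Gamma^2b+w\chi\,O^*(g\varepsilon^2),\quad \dot a=-w\Gamma ab+w\chi\,O^*(\varepsilon^2),\quad \dot Z_i=\tfrac12wv_i+w\chi\,O^*(\varepsilon^2). \tag{3.1}$$

*Moreover, with the kernel $D$ of Step 4 below,*

$$\kappa=\tfrac12\Gamma b_2+O^*(\varepsilon^2),\qquad b_2:=\int_q\hat\jmath\,\hat D^2\lesssim\ln(1/g)+T/m . \tag{3.2}$$

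*Proof.* The tree bound started at time zero loses a large factor. We use it only to show that old vertices are almost local, and restart the bound over a window in which the loss is small.

**Step 1: crude bounds.** By (H), $\int_0^t\kappa w\chi\lesssim g^{-\sigma}$. Let $\Lambda$ stand for any factor $\exp O(g^{-\sigma})$. From (2.9),

$$\|P_{ts}\|=\frac{\chi_t}{\chi_s}\exp\int_s^t\kappa w\chi .$$

Dropping the last term in the equation for $Z_i$ gives $\int|x|^2G\le\Lambda\chi^2$. This also covers the periodic time direction, where second moments of even kernels are subadditive. Next, (2.6) and $w=-\partial_tm^2+w\kappa$ give

$$\hat P_{ts}(q)\lesssim\frac{|q|^2+m_s^2}{|q|^2+m_t^2}\,\exp\int_s^t\kappa w\chi . \tag{3.3}$$

Insert the initial Feynman trees in (2.11). For every $s\le t$, this bounds $F_n(s)$ and $F_n'(s)$ by trees with point vertices, the marked vertex having two legs. All their lines have weight at most $\Lambda\chi_s$ and second moment at most $\Lambda\chi_s^2$. Their legs, $P_{s0}*G_0^0$ for $s\ge0$ and $G_s^0$ for $s<0$, have Fourier transform at most $\Lambda/(|q|^2+m_s^2)$.

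**Step 2: diagrams in a window.** Let $\Delta=g^{-2\sigma}$, and define $s_1,s_2$ by $\chi_{s_i}=e^{-i\Delta}\chi_t$. On $[s_2,t]$, $g$ changes by at most a factor 2, and $\int\kappa w\chi=O^*(\varepsilon)\ll1$. A factor $e^{-\mathrm{const}\cdot\Delta}$ outweighs $\Lambda$ and every power of $g$. We call terms that carry such a factor negligible.

Consider trees from $s\in\{s_1,s_2\}$ to a time $t'\le t$ with $\chi_{t'}\ge e^\Delta\chi_s$. Divide each $l$-leg vertex by $\chi_s^l$, and put these factors on the lines. The elements are then as follows.

- A leg is $\chi_sP_{t's}=:\chi_s\delta+D$, and an internal line is $\chi_s^2I_{t's}$. Both have weight $\chi_{t'}(1+O^*(\varepsilon))$. Both have variance $O^*(\chi_{t'})$ in the directions that we follow.
- We have $0\le\hat D\lesssim(|q|^2+m_{t'}^2)^{-1}$. For $|q|\le m_s$ this is (3.3). For larger $|q|$ the exponent in $\hat P$ is at most $2m_s^2/|q|^2$.
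- The quartic vertex has weight $\Gamma_s=O^*(g)$, and the marked two-leg vertex has weight $a_s\le1$. By Step 1, their second moments are at most $\Lambda\chi_s$.
- Any higher vertex replaces internal lines of weight $\chi_{t'}$ by factors $\Lambda\chi_s$, so it is negligible.

Since $j(0)\lesssim\ell^{-3}$, we have $\int_{|q|>R}\hat\jmath\,|q|^{-4}\lesssim(R\ell)^{-3}$ for $R\ge T$. With (H), this and the same bound on $j(0)$ give

$$\int_q\frac{\hat\jmath}{(|q|^2+m^2)^2}\lesssim\ln\frac1g+\frac Tm,\qquad \int_q\frac{\hat\jmath}{|q|^2+m^2}\lesssim g^{-3\rho-7}m^2 . \tag{3.4}$$

Applying $\mathcal L$ at time $t'$ joins two legs into a closing line $(\chi_s\delta+D)*j*(\chi_s\delta+D)$. We estimate a diagram by the supremum of each closing line times the weight of the remaining tree.

The part $D*j*D$ has supremum $O^*(\varepsilon/g)$ by (3.4). For the other parts, first bound the adjacent vertex as in Step 1 and convolve its leg into the closing line. The supremum is then at most $\Lambda\chi_sg^{-3\rho-7}m_{t'}^2$, which is negligible.

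An extra factor $x_i^2$ between two external points costs $O^*(\chi)$, since the displacement is a sum along the tree.

**Step 3: the error of the tree bound.** Let $E_n=\mathcal T_n(t,s_1)-F_n(t)\ge0$, and define $E_n'$ in the same way. By (2.9),

$$E_4=\int_{s_1}^tw\,P_{tt'}^{\otimes4}\,\mathcal LF_6(t')\,dt' .$$

For $E_6$ the source is $\mathcal LF_8$, plus terms bounded by $\mathcal T_4\bowtie E_4$. For $E_2'$ it is $\mathcal LF_4'$. For $E_4'$ it is $\mathcal LF_6'$, plus terms bounded by $E_2'\bowtie\mathcal T_4$ and $\mathcal T_2'\bowtie E_4$.

Bound all these functions by trees from $s_2$. Step 2 applies, because $t'\ge s_1$. Compared with the corresponding tree, each resulting diagram has one more quartic vertex, one closing line and one more internal line.

The extra internal line can be chosen inside the function on which $\mathcal L$ acts, so its weight is $O(\chi_{t'})$. Since $\int w\chi\,dt'\lesssim\Delta$, the total extra factor is $O^*(\varepsilon)$. The same is true after closing two more legs at time $t$. Thus

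$$\begin{gathered}\|E_4\|=O^*(g\varepsilon\chi^4),\qquad \|E_2'\|=O^*(\varepsilon\chi^2),\qquad \|\mathcal LE_6\|=O^*(g\varepsilon^2\chi^5),\\ \|\mathcal LE_4\|=O^*(\varepsilon^2\chi^2),\qquad \|\mathcal LE_4'\|+\int x_i^2\mathcal LE_4=O^*(\varepsilon^2\chi^3).\end{gathered} \tag{3.5}$$

In particular, $\Gamma_{s_1}=\Gamma+O^*(g\varepsilon)$ and $a_{s_1}=a+O^*(\varepsilon)$.

Similarly, for $t'\in[s_1,t]$, the difference $P_{t's_1}*G_{s_1}-G_{t'}=\int wP*\mathcal LF_4$ has weight $O^*(\varepsilon\chi_{t'})$ and second moment $O^*(\varepsilon\chi_{t'}^2)$. Step 1 gives $\chi_{s_1}-\hat G_{s_1}\le\Lambda|q|^2\chi_{s_1}^2$. With the bound on $\hat D$, this yields

$$|\chi_{s_1}\hat P_{t's_1}-\hat G_{t'}|\le O^*(\varepsilon\chi_{t'})+\Lambda\chi_{s_1}. \tag{3.6}$$

**Step 4: the main terms.** Now let $D=\chi_{s_1}(P_{ts_1}-\delta)$. By (3.6), $\hat D=\hat G+O^*(\varepsilon\chi)$. Insert (3.6) in the definition of $I$ and compare with (2.9). This gives $\chi_{s_1}^2\hat I_{ts_1}=\hat G+O^*(\varepsilon\chi)$ as well. The variance of $P_{ts_1}$ is $2Z_i\chi+O^*(\varepsilon\chi)$.

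Evaluate the once-closed trees in momentum space. Loop momenta $|q|>me^{\Delta/4}$ are negligible, by the bound preceding (3.4). For smaller momenta, the moment bound of Step 2 lets us replace each vertex by its weight, with negligible error.

Of the ten trees in $\mathcal T_6$, four have both closed legs on one vertex and six do not. Of the four trees in $\mathcal T_4'$, two carry the mark on a closed leg. With (3.4) and (3.5) we obtain

$$\begin{aligned}
\|\mathcal LF_4\|&=\tfrac12\Gamma\chi^2b_2+O^*(\varepsilon^2\chi^2),\\
\|\mathcal LF_6\|&=\Gamma^2\chi^4(2\chi b_2+3b)+O^*(g\varepsilon^2\chi^5),\\
\|\mathcal LF_4'\|&=a\Gamma\chi^2(\chi b_2+b)+O^*(\varepsilon^2\chi^3),\\
\textstyle\int x_i^2\mathcal LF_4&=4Z_i\kappa\chi^3+O^*(\varepsilon^2\chi^3).
\end{aligned}$$

The last line uses that the legs are even, so that their variances add. The first line, with (3.4), is (3.2). Substituting in (2.10) cancels the terms proportional to $\kappa$ and gives (3.1). ∎

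## 4. Susceptibility and phase diagram near the QCP

### 4.1 Zero temperature

**Propagating (H).** Suppose that $W_t/2\le m^2\le4W_t$. Then $(1+t)^{-\rho/2}\lesssim m\ell\lesssim1$, and $1+t\lesssim1/g$. So the last two conditions of (H) hold.

By (2.12) and (3.1), $Z_i\asymp1$. The bounds (2.6) and $\hat G\ge\chi-\chi^2\sum_iZ_iq_i^2$ then give $b\asymp\chi$. From (3.1),

$$\frac{d}{d\lambda}\frac1\Gamma=\frac{3b}{\chi}+O^*(g),\qquad \frac d{d\lambda}\big(a\Gamma^{-1/3}\big)=O^*(g^{5/3}). \tag{4.1}$$

Therefore $\Gamma\asymp g$, $\kappa\lesssim g\ln(1/g)$ and $a\asymp(g/u)^{1/3}$. These bounds are strictly stronger than (H), so (H) persists.

If $m^2$ reaches $4W$ at a time $t_*$, then $m^2\ge3W_{t_*}$ at all later times. Hence $\lambda$ grows by at most $\ln(4/3)$, and the same bounds hold for ever.

**The QCP.** The ratio $X=m^2/W$ obeys $\dot X=(w/W)(X-1+\kappa)$, with $w/W\ge2$. It can therefore leave $[1/2,4]$ only transversally. For $r=-W_0/4$ it leaves downward, and for $r=W_0/4$ upward.

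Let $R_t$ be the interval of those $r$ for which $X$ has not left by time $t$. For large $t$, the map $r\mapsto m_t^2$ sends $R_t$ onto $[W_t/2,4W_t]$.

From here on, constants may depend on $u$. On $R_t$ we have $\lambda=2t+O(\ln t)$, and $|R_t|\asymp t^{1/3}W_t$. The intervals shrink to one point, where $\chi=\infty$, while $\chi<\infty$ above it. This point is $r_c$.

**Moments.** For $r\in R_t$ and every $n$,

$$\int x_i^{2n}G\lesssim\chi^{n+1},\qquad G(x)\lesssim g^{-3\rho-7}m^2\,(m|x_0|)^{-2n}\quad(n\ge2). \tag{4.2}$$

For the first bound, let $Y=\chi^{-2}\int x_i^{2n}G$. By induction on $n$, (2.9) gives $\dot Y\le2\kappa w\chi Y+O(w\chi^n)$. Since $\kappa$ is small, $Y\lesssim\chi^{n-1}$.

For the second, integrate $\partial_t(x_0^{2n}G)\lesssim w\|j*G\|_\infty\int x_0^{2n}G$, using (3.4). The estimates in the time direction involve no moments of $j$, so they also hold after $t_*$.

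**Uniformity in $r$.** The bound $F_2'\le G*G$ gives $|\partial_rZ_i|\lesssim\chi$. The identity $a=1-\frac12\chi^{-2}\iint F_4(0,x,z,z)\,dx\,dz$ and Step 1 give $|\partial_ra|\lesssim\chi^2$.

So for $r\in R_t$, the values of $Z_i$ and $a$ at time $t/4$ differ from those at $r_c$ by $O(e^{-t/2})$. After time $t/4$, (3.1) and (4.1) change $Z_i$ and $a\Gamma^{-1/3}$ by $O(t^{-1/2})$. In particular, for positive constants $Z$ and $c$,

$$Z_0=Z+O(t^{-1/2}),\qquad Z_1=Zc^2+O(t^{-1/2}).$$

**The propagator.** Let $Q=Z(\omega^2+c^2k^2)$. For $r\in R_t$ and all $q$,

$$\big|\hat G-(m^2+Q)^{-1}\big|\lesssim t^{-1/8}\chi . \tag{4.3}$$

For $|q|^2>t^{1/8}m_t^2$ this follows from (2.6). For smaller $q$, let $f=1/\hat G-m^2$, and start at the time $s$ at which $m_s^2=t^{1/2}m_t^2$. There, Taylor's formula and (4.2) give $f=Q+O(t^{-1/4}m_t^2)$. By (2.9),

$$|\dot f|\le w\,\big[1-\hat\jmath+2\kappa(\chi/\hat G)^2\big].$$

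As long as $f\lesssim t^{1/8}m_t^2$, we have $\chi/\hat G\lesssim t^{1/8}$. The total change of $f$ is then $O(t^{-1/4}m_t^2\ln t)$. So this condition persists, and (4.3) follows.

By (4.3) and (2.6), $b/\chi=(32\pi^2Z^2c^3)^{-1}+O(t^{-1/10})$. Integrating (4.1), we find for $r\in R_t$

$$\Gamma=\frac{16\pi^2Z^2c^3}{3t}\big(1+O(t^{-1/10})\big),\qquad a=\frac{A}{t^{1/3}}\big(1+O(t^{-1/10})\big), \tag{4.4}$$

with a constant $A>0$.

For $r>r_c$, the exit time is $t_*=L+O(\ln L)$, and later changes of $a$ lie within the error in (4.4). Integrating $\partial_rm^2=a$ proves the theorem at $T=0$.

### 4.2 Low temperature

In the rest of this section $L=\ln(1/T)$. Put $M=TL^\sigma$, and define $t_1=L+O(\ln L)$ by $W_{t_1}=M^2$.

**Matching to $T=0$.** Iterating (2.8) bounds $G_\beta$ by the periodization of the zero-temperature function $G_\infty$. Now sum the second inequality of (2.8) over $\beta,2\beta,4\beta,\dots$, and use (4.2) with $n$ large. Whenever the zero-temperature mass is at least $M/2$, this gives

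$$|\hat G_\beta(q)-\hat G_\infty(q)|\le\chi_\infty-\chi_\beta\le L^{-10}\chi_\infty . \tag{4.5}$$

If $r$ lies above $R_{t_1}$, the final zero-temperature mass satisfies $m^2\ge3M^2$. Then (4.5) applies at $t=\infty$, the term $T^2$ is smaller than $m^2$ by a factor $L^{-2\sigma}$, and (2.3) follows.

So let $r\in R_{t_1}$. For $t\le t_1$, (4.5) transfers $b\asymp\chi$ and (4.3) to temperature $T$. Hence (H) propagates as before. The Matsubara sum in $b$ differs from the integral by a relative $O(T/m)$, which changes $1/\Gamma$ by $O(1)$ in total. Also, (4.2), (4.5) and the Cauchy–Schwarz inequality match $Z_1$ to its value at $T=0$. At time $t_1$, therefore,

$$\Gamma=\Gamma_*\big(1+O(L^{-1/10})\big),\qquad \Gamma_*=\frac{16\pi^2Z^2c^3}{3L},\qquad Z_1=Zc^2+O(L^{-1/10}). \tag{4.6}$$

**Beyond $t_1$.** Follow the flow as long as $m\ge m_*:=TL^{-9/10}$. In this range $\lambda$ grows by $O(\ln L)$, and

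$$g\asymp1/L,\qquad \varepsilon\lesssim L^{-1/10},\qquad m\ell\gtrsim L^{-1-\rho/2}.$$

Since $b\lesssim\chi(1+T/m)$, the Proposition preserves both (H) and (4.6). It also gives $\kappa\lesssim L^{-1}(\ln L+T/m)$. Changing variable to $m^2$, we get for $s\ge t_1$

$$\int_s^tw\kappa\lesssim L^{-1}\big(m_s^2\ln L+Tm_s\big). \tag{4.7}$$

Let $\kappa^c$ refer to the trajectory at $(r_c,0)$, which also obeys (4.7). Let $y$ be the difference of the zero-temperature values of $m_{t_1}^2$ at $r$ and at $r_c$. By (4.4),

$$y=A(r-r_c)L^{-1/3}\big(1+O(L^{-1/10})\big). \tag{4.8}$$

The mass of the critical trajectory tends to zero. Subtracting the two mass equations gives

$$m_t^2=y+W_t+\int_{t_1}^tw\kappa-\int_{t_1}^\infty w\kappa^c+O(T^2L^{-5}). \tag{4.9}$$

By (4.7), both integrals are $O^*(T^2/L)$. This already proves (2.3) when $y\ge T^2L^{-1/2}$.

**The thermal term.** Suppose $|y|\le T^2L^{-1/2}$, and define $t_2$ by $W_{t_2}=T^2L^{-\sigma}$. By (4.9), $m^2=W(1+O^*(L^{-1/2}))$ on $[t_1,t_2]$, for both trajectories. By (4.7), times after $t_2$ contribute only $O(T^2L^{-1-\sigma/2})$.

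On $[t_1,t_2]$, the difference $e(q)=\hat G-(m^2+Q)^{-1}$ obeys

$$|\dot e|\le2w\chi|e|+O\big(w\kappa\chi^2+wv_1\chi\big).$$

Since $\chi$ grows only by a factor $O(L^{3\sigma})$, Gronwall's inequality extends (4.3) to $|e|=O^*(L^{-1/8})\chi$. Insert this in $\ln\hat P=\int w\hat\jmath\hat G$. For all $q$,

$$\ln\hat P_{ts_1}=\ln\frac{m_{s_1}^2+Q}{m_t^2+Q}+O^*(L^{-1/8}).$$

Thus $\hat D=(W+Q)^{-1}(1+O^*(L^{-1/8}))$ for $|q|\le me^{\Delta/4}$, and larger momenta are negligible. By (3.2) and (4.6), on both trajectories,

$$\kappa=\frac{\Gamma_*}2\int_q\frac{\hat\jmath_t}{(W_t+Q)^2}+O^*(L^{-11/10}).$$

The two expressions differ only in the frequency sum. With $E^2=c^2k^2+W/Z$,

$$\Big(T\sum_\omega-\int\frac{d\omega}{2\pi}\Big)\frac1{(W+Q)^2}=-\frac{\partial}{\partial W}\,\frac1{ZE\,(e^{E/T}-1)} .$$

In this difference we may replace $\hat\jmath_t$ by 1, at a relative cost $O(e^{2t_2}T^2)=O(L^{\sigma-\rho})$. Since $w\,dt=-dW$, the integral over $t$ is then explicit.

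The endpoint $W=M^2$ is exponentially small. The other endpoint gives, up to a relative $O(L^{-\sigma/2})$,

$$\int\frac{d^3k}{(2\pi)^3}\frac1{Zc|k|\,(e^{c|k|/T}-1)}=\frac{T^2}{12Zc^3}.$$

Finally, $\Gamma_*/(24Zc^3)=B/L$. For $t\ge t_2$, as long as $m\ge m_*$, we have proved

$$m_t^2=y+\frac{BT^2}{L}+W_t+O(\delta_T),\qquad \delta_T=T^2L^{-1-\sigma/2}. \tag{4.10}$$

### 4.3 The critical line

Note that $m_*^2\ll\delta_T$, and take $C$ large.

If $y+BT^2/L\ge C\delta_T$, the mass never reaches $m_*$. Letting $t\to\infty$ in (4.10) gives (2.3). At $y=0$, (4.6) then gives the formula for $\xi$ in (2.4). For smaller $y$, monotonicity in $r$ gives $1/\chi=O(\delta_T)$, so (2.3) holds there too.

If $y+BT^2/L=-C\delta_T$, then (4.10) forces the mass to reach $m_*$. The full model therefore has $m\le m_*$.

Near the transition the effective coupling is no longer small, and we use (2.7) instead of the flow. By (2.6), $\int G^2\lesssim L+T/m$. Hence $\chi$ becomes infinite once $r$ is lowered by at most a constant times

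$$\int_0^{m_*^2}\Big(L+\frac Tm\Big)dm^2\lesssim T^2L^{-4/5}.$$

By (4.8), this changes $y$ by $O(T^2L^{-17/15})\ll\delta_T$. So $y=-BT^2/L+O(\delta_T)$ at $r=r_c(T)$, which is the first formula of (2.4). The theorem is proved, with $\theta=\sigma/2$. ∎

## 5. Low-temperature quantum critical laws

The theorem covers the four paths considered in [2]. Below, $\simeq$ means that the ratio tends to one.

### 5.1 Varying $r$ at $T=0$

$$\chi\simeq\frac{1}{A(r-r_c)}\Big[\frac12\ln\frac1{r-r_c}\Big]^{1/3}. \tag{5.1}$$

This is the four-dimensional law of [7], here for continuous imaginary time.

### 5.2 Varying $T$ at $r=r_c$

$$\chi\simeq\frac{9}{2\pi^2Z}\,\frac{\ln(1/T)}{T^2},\qquad \xi\simeq\frac{3c}{\sqrt2\,\pi}\,\frac{[\ln(1/T)]^{1/2}}{T}. \tag{5.2}$$

The amplitudes depend on the model only through the ground-state constants $Z$ and $c$.

### 5.3 Varying $r$ at fixed low $T$

If $r-r_c(T)\gg T^2L^{-2/3-\theta}$, then

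$$\chi\simeq\frac{L^{1/3}}{A\,[r-r_c(T)]}. \tag{5.3}$$

The logarithm stops growing at $\ln(1/T)$ as the critical line is approached.

### 5.4 Varying $T$ at fixed $r<r_c$

Let $r=r_c(T_c)$. Inverting (2.4) gives

$$T_c\simeq\Big[\frac AB(r_c-r)\Big]^{1/2}\Big[\frac12\ln\frac1{r_c-r}\Big]^{1/3}. \tag{5.4}$$

For $T\ge T_c$ and $L=\ln(1/T)$, (2.3) becomes

$$\frac1\chi=\frac{B}{L}\big[T^2-T_c^2+O(T^2L^{-\theta})\big]. \tag{5.5}$$

## 6. Crossover and comparison with earlier results

Let $\tau=T_c/T$, and send $T_c\to0$ at fixed $\tau\in(0,1)$. By (5.5), $BT_c^2\chi/\ln(1/T_c)$ converges to $(\tau^{-2}-1)^{-1}$. Measured against $T-T_c$, this limit curve has the effective exponent

$$\gamma_{\rm eff}(\tau)=\frac2{1+\tau}. \tag{6.1}$$

So the crossover from exponent 1 to exponent 2, derived in [2] and compared there with data on ferroelectric oxides, is exact in this limit.

The thermal logarithms of [2] do not hold for the crystal (2.1):

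| Quantity | Ref. [2] | Proved here |
|---|---|---|
| $\chi(r_c,T)$ | $T^{-2}[\ln(1/T)]^{1/3}$ | $T^{-2}\ln(1/T)$ |
| $\xi(r_c,T)$ | $T^{-1}[\ln(1/T)]^{1/6}$ | $T^{-1}[\ln(1/T)]^{1/2}$ |
| $r_c-r_c(T)$ | $T^2$ | $T^2[\ln(1/T)]^{-2/3}$ |

The difference arises in Eqs. (3.16) and (4.5) of [2]. There the renormalization of the mass and of the coupling inside the thermal integral is dropped as being of higher order. That step requires $u\ln(1/T)\ll1$.

The amplitude $2\pi^2/9$ agrees with Sachdev's expansion [4] when $3-d$ is replaced by $1/\ln(1/T)$. The exponent $1/3$ in (5.4) is the scalar case of the prediction in [5].

## 7. Concluding remarks

We have obtained the susceptibility, the thermal correlation length at $r_c$ and the critical line of a three-dimensional quantum crystal near its QCP. The results hold at fixed anharmonicity and arbitrarily low temperature. The signs of the connected correlations replace the convergence estimates that a perturbative RG lacks.

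The proof has three limits. It needs $\eta>0$, because the tail supplies the cutoff that is removed along the flow, so the strictly nearest-neighbour crystal is not covered. It needs small $u$ and a scalar order parameter. Finally, (2.3) does not resolve the strip of relative width $L^{-\theta}$ around the critical line, which contains the region where classical three-dimensional Ising exponents are expected.
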